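\documentclass{amsart}
\usepackage{a4wide,enumerate,amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thme}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\centra}{\mathscr{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\claim}[2]{\medskip\noindent\underline{Claim #1}: \emph{#2}\par\medskip\noindent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Finite quotients of norm one groups]{Can the norm one group of a division algebra have a non-solvable finite quotient?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Prasad and Rapinchuk predicts that all finite quotients of the group of rational points of an anisotropic reductive group over an infinite field are solvable. We prove it for the groups of inner type $A$, over every infinite field. In particular, if $D$ is any finite-dimensional division algebra, then every finite quotient of $\SL_1(D)$ is solvable. It follows that a finite building arising from a BN-pair for such a group, split or not, is a product of buildings of rank one.
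\end{abstract}

\maketitle

\section{Introduction}

In 2002, Andrei Rapinchuk, Yoav Segev and Gary Seitz~\cite{RSS} proved that \emph{if a division algebra $D$ has finite dimension over its center, then every finite quotient of $D^\times$ is solvable}. Nothing is assumed about the center. Their theorem is the model for the following prediction, recorded in~\cite[\S1]{CM}.

\begin{conjecture}[Prasad--Rapinchuk]
If $G$ is an anisotropic reductive group over an infinite field $k$, then $G(k)$ has no non-solvable finite quotient.
\end{conjecture}

Pierre-Emmanuel Caprace and Timoth\'ee Marquis~\cite{CM} met this problem while asking whether an anisotropic group can have a Tits system. They conjectured that its split spherical BN-pairs are trivial, and this was proved by Gopal Prasad~\cite{Prasad} (see also~\cite{AZ}). They also explained how the BN-pairs whose building is finite are tied to the finite quotients of $G(k)$. Without a splitting hypothesis, their question thus leads to the conjecture above.

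Over a global field, the conjecture follows from that of Margulis--Platonov. The latter was completed for inner type $A$ in~\cite{RP,Segev,SS,RSS}, and the remaining types are treated in the recent preprints~\cite{OA1,OA2}. Over an arbitrary field it has, as far as we know, remained open even for the most basic family of anisotropic semi-simple groups, namely the groups $\SL_1(D)$ of elements of reduced norm one. Our main result settles this case.

\begin{thme}\label{1}
Let $D$ be a division algebra of finite dimension over its center, and let $H$ be a group with $[D^\times,D^\times]\leq H\leq D^\times$. Then every finite quotient of $H$ is solvable. In particular, every finite quotient of $\SL_1(D)$ is solvable.
\end{thme}

We say that a semi-simple $k$-group is of \textbf{inner type $A$} if its simply connected cover is a product of Weil restrictions of groups $\SL_1$ of central simple algebras.

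\begin{thme}\label{2}
Let $G$ be a reductive group over an infinite field $k$ whose semi-simple anisotropic kernel is of inner type $A$. Then every finite quotient of $G(k)$ is solvable. In particular, the Prasad--Rapinchuk conjecture holds whenever the derived group of $G$ is of inner type $A$.
\end{thme}

Returning to Tits systems, we obtain the following.

\begin{thme}\label{3}
Let $G$ be as in Theorem~\ref{2}, and let $(B,N)$ be a BN-pair for $G(k)$ such that $B$ has finite index. Then each irreducible factor of the associated building has rank one, and its cardinality is a prime power.
\end{thme}

Rank one does occur: if $D$ is the quaternion division algebra over $\QQ_2$, then $\SL_1(D)$ maps onto the $2$-transitive group $\mathrm{Alt}(4)$. The conjecture itself is not settled here for outer type $A$ or for the other types.

Let us explain why Theorem~\ref{1} does not follow formally from~\cite{RSS}. If $k$ is the center of $D$, the Abelian group $D^\times/k^\times\SL_1(D)$ is usually infinite. A normal subgroup of finite index in $\SL_1(D)$ might therefore have infinitely many conjugates under $D^\times$, in which case their intersection has infinite index. Over number fields, Rapinchuk and Potapchik~\cite{RP} pass from $\SL_1(D)$ to $D^\times$ by local--global arguments, which have no counterpart over a general field. We use~\cite{RSS} when the number of conjugates is finite, and our work is concerned with the other case.

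The overall plan, which is to construct a valuation and pass to the residue algebra, is that of~\cite{RSS} (see also~\cite{ERS}), but the valuation is obtained differently. Several ingredients have precedents. Additive amenability was applied to multiplicative subgroups of finite index in~\cite{BS}, and it is combined with finite colorings in~\cite{OA1}. Valuations are extracted from colorings in~\cite{HS}, and the description of field topologies by infinitesimals follows~\cite{PZ}. The principle that a Boolean function of many variables cannot have low degree modulo two different primes is studied in~\cite{GLSh}. The classification of the finite simple groups is used twice, through~\cite{RSS} and in Proposition~\ref{visible}.

\subsection*{General conventions} Reductive groups are connected, and centralizers are denoted by $\centra$. A random element of a finite set is uniformly distributed, and random choices are independent. The distance between probability laws is the total variation distance.

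\section{Proof of Theorem 1}

\subsection{Heuristic sketch}
Suppose that $H$ maps onto a non-solvable finite group $F$, and that the kernel has infinitely many conjugates. Then $D^\times$ maps into something like the wreath product of $F$ with the Abelian group $A=D^\times/H$. In such a group, the centralizer of a well-chosen element $w$ can move a base point of $A$, roughly speaking, only along the orbit of $w$ (Proposition~\ref{centralizer}). Since $w$ commutes with $w+\lambda$ for all scalars $\lambda$, this restricts the class in $A$ of a sum. We record a finite amount of information about these classes as a coloring of $D$. Averaging over F\o lner sets then shows that in a random sum one term dominates the others (Proposition~\ref{dominate}). This notion of domination comes from an absolute value, and the residue algebra is a smaller counterexample.

\subsection{Class functions on a coset}
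Let $S=L^m$, where $L$ is a non-Abelian finite simple group. We view $S$ as a normal subgroup of $\Aut(S)=\Aut(L)\wr\mathrm{Sym}(m)$. Let $\eta\in\Aut(S)$. A prime $p$ is \textbf{visible} in the coset $S\eta$ if there are a class function $\varphi\colon\Aut(S)\to\QQ$ and a function $a\colon S\to\QQ$ with $\sum_\sigma a(\sigma)=0$ such that
$$\psi(x):=\sum_{\sigma\in S}a(\sigma)\varphi(\sigma x)\in 1+p\ZZ_{(p)}$$
for every $x$ which is conjugate in $\Aut(S)$ to an element of $S\eta$. Note that $\psi$ has mean zero on every coset of $S$.

\begin{prop}\label{visible}
At least two primes are visible in $S\eta$.
\end{prop}
\begin{proof}
An element $x\in\Aut(S)$ permutes the factors of $S$. Each cycle $c$ of this permutation has a cycle product $x_c\in\Aut(L)$, well defined up to conjugacy. Let $\zeta$ be one of the cycle products of $\eta$. Say that $p$ \emph{appears} if some integer-valued class function on $\Aut(L)$ has a mean over $L\zeta$ whose denominator is divisible by $p$. Say that $p$ is \emph{linear} if there is a $\QQ[\Aut(L)]$-module $V$, non-trivial and absolutely irreducible for $L$, whose reduction modulo $p$ has a trivial composition factor.

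\claim{1}{A prime which appears is visible.}
Let $\varphi_0$ be the given function and $\theta_0$ its mean. Redefine $\varphi_0$ to be $1$ outside the conjugates of $L\zeta$, and set $\varphi(x)=\prod_c\varphi_0(x_c)$. For random $x\in S\eta$, the cycle products are independent and uniform in their cosets. Hence the mean $\theta$ of $\varphi$ on $S\eta$ is a positive power of $\theta_0$. Let $a_0$ be the indicator function of $1\in S$ minus the constant $1/|S|$. Taking $a=-a_0/\theta$ gives $\psi=1-\varphi/\theta$, as required.

\claim{2}{A linear prime is visible.}
In a basis of a lattice adapted to a composition series modulo $p$, some diagonal coefficient $g\mapsto f(gv)$ of $V$ is $\equiv1$ on $\Aut(L)$. The group $\Aut(S)$ acts on $V^{\otimes m}$; let $\varphi$ be the character. The coefficient $x\mapsto f^{\otimes m}(xv^{\otimes m})$ is $\equiv 1$, and it has the form $\mathrm{tr}(\Theta x)$ for an endomorphism $\Theta$. As $V^{\otimes m}$ is non-trivial and absolutely irreducible for $S$, the density theorem gives $\Theta=\sum a(\sigma)\sigma$ with $\sum a(\sigma)=0$.

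\claim{3}{There are two primes each of which appears or is linear.}
We use the classification, and refer to~\cite[Ch.~2]{GLS} for the automorphisms of the groups of Lie type. Observe first:
\begin{enumerate}
\item[$(*)$] if $x\in L\zeta$ and $\Aut(L)=L\,\centra(x)$, then all prime divisors of $|\centra_L(x)|$ appear.
\end{enumerate}
Indeed, the class of $x$ then has density $1/|\centra_L(x)|$ in $L\zeta$. Taking $x=1$ settles the case $\zeta\in L$, so we assume $\zeta\notin L$.

Suppose that $L$ is alternating of degree $\neq6$, sporadic, the Tits group, or $\PSL_2(q)$ with $q$ prime. Then $|\Out(L)|=2$. A $2$-element of $L\zeta$ normalizes a Sylow $2$-subgroup of $L$, and so centralizes an involution of $L$. Moreover $L\zeta$ contains an element whose order is not a power of $2$. This is clear for $\mathrm{Sym}(n)$ and $\mathrm{PGL}_2(q)$, and is read off from~\cite{Atlas} for the other groups. By $(*)$, both $2$ and an odd prime appear.

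In the remaining cases $L$ is of Lie type (with $\mathrm{Alt}(6)=\PSL_2(9)$), and $\Aut(L)$ acts on its building. Let $K$ be the stabilizer of an apartment, so that $\Aut(L)=LK$. The group $K$ induces $W\rtimes\Gamma$ on the apartment, where $W$ is the Weyl group and $\Gamma$ is a group of diagram automorphisms. The set $K\cap L\zeta$ maps onto a coset $W\gamma$ with $\gamma\in\Gamma$, with fibers of equal size. Take an integer-valued class function on $W\rtimes\Gamma$, inflate it to $K$ and induce it to $\Aut(L)$. Since coset representatives for $K$ can be taken in $L$, the result has the same mean on $L\zeta$ as the original function on $W\gamma$.

Let $x\in W\gamma$. If $x=\gamma$ or $|\Gamma|\leq2$, the class of $x$ meets $W\gamma$ in a single $W$-class, so all prime divisors of $|\centra_W(x)|$ appear. Since $\gamma$ commutes with the longest element $w_0$, the prime $2$ appears. If $3$ divides $|W|$, then $3$ appears as well, by the following choices of $x$:
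\begin{itemize}
\item $x=\gamma$, if $\gamma=1$ or $W$ has type $D_n$;
\item the central element $w_0\gamma$, if $\gamma\neq1$ and $W$ has type $A_n$ or $E_6$;
\item an element whose square is a Coxeter element, if $\gamma\neq 1$ and $W$ has type $G_2$ or $F_4$.
\end{itemize}

It remains to find an odd prime when $W$ has type $A_1$, $B_2$ or $I_2(8)$. If $L$ is $\mathrm{Sp}_4(2^f)$ or ${}^2F_4(2^f)$, then $\Aut(L)=L\langle g\rangle$ where $g$ centralizes ${}^2B_2(2)$ or ${}^2F_4(2)$ respectively. Thus $5$ appears, by $(*)$.

Otherwise, either $L$ has rank one, or it is $\mathrm{PSp}_4(q)$ with $q$ odd, $\mathrm{PSU}_4(q)$ or $\mathrm{PSU}_5(q)$. Let $\Omega$ be the set of chambers in the first case, and the set of isotropic points in the second. The $\Aut(L)$-module of functions $\Omega\to\QQ$ with sum zero is absolutely irreducible for $L$ in the first case. In the second case $L$ has permutation rank $3$, and this module is the sum of two such modules, the eigenspaces of the collinearity graph (whose eigenvalues are integers). If $p$ divides $|\Omega|$, the constant function has sum zero modulo $p$, so $p$ is linear. Finally, $|\Omega|$ is a multiple of $q^2+1$ or of $q^3+1$, or it equals $q+1$ with $q$ not prime. In each case it has an odd prime divisor.
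\end{proof}

\subsection{A minimal counterexample}
Write $D'=[D^\times,D^\times]$. It suffices to prove Theorem~\ref{1} for $H=D'$, and we assume that this fails.

Define the \textbf{dimension} of a field to be its transcendence degree over the prime field, plus one in characteristic zero. A finite quotient of $D'$ is generated by the images of finitely many commutators. Hence every counterexample contains one which is a form of it over a finitely generated subfield of its center. We may thus fix a counterexample $D$ whose center $k$ is finitely generated, and such that no counterexample has a center of smaller dimension. The field $k$ is countably infinite. Let $n\geq2$ be the degree of $D$, and set $r=n^2$.

Let $F$ be a non-solvable finite group all of whose proper quotients are solvable. Then $F$ has a unique minimal normal subgroup $S$, which is a power of a non-Abelian simple group, and $\centra_F(S)=1$. In particular $F\leq\Aut(S)$ and $F$ has trivial center. Since $D'$ has such a quotient, so does $k^\times D'$. By Wedderburn's factorization theorem~\cite[(16.9)]{Lam}, the group $D^\times/k^\times D'$ has exponent dividing $n$.

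Among the groups $H$ with $k^\times D'\leq H\leq D^\times$ that have a non-solvable finite quotient, choose one for which the exponent $d$ of $A:=D^\times/H$ is minimal. By~\cite{RSS} we have $d>1$. Fix a surjection $\omega\colon H\to F$, with $F$ and $S$ as above.

We write $\bar b\in A$ for the class of $b\in D^\times$, and $\tilde\beta\in D^\times$ for a fixed representative of $\beta\in A$. Set
$$\omega_b(h)=\omega(bhb\inv),\qquad N_{\bar b}=\ker\omega_b,\qquad M=\bigcap_{\beta\in A}N_\beta.$$
Up to an inner automorphism of $F$, the map $\omega_b$ depends only on $\bar b$. The group $M$ is normal in $D^\times$. It contains $k^\times$ and all $E$-th powers, where $E=d|F|$. In particular it is Zariski dense in $D$.

\begin{lemma}\label{frames}
For every $\rho$, there is a subgroup $U\cong(\ZZ/d)^\rho$ of $A$ such that $N_u\neq N_1$ for all $u\in U\setminus\{1\}$.
\end{lemma}
\begin{proof}
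Let $A_0=\{\beta\mid N_\beta=N_1\}$ and let $\ell$ be a prime dividing $d$. Suppose that $(A/A_0)^{d/\ell}$ is finite, and let $H_1\leq D^\times$ be the pre-image of $A^{d/\ell}$. Then $N_1$ has finitely many $H_1$-conjugates. The action of $H_1$ on the quotient of $H$ by their intersection gives a non-solvable finite quotient of $H_1$, against the minimality of $d$.

So $(A/A_0)^{d/\ell}$ is infinite for each $\ell$. Being a direct sum of cyclic groups, $A/A_0$ therefore contains $(\ZZ/d)^\rho$. This subgroup lifts to $A$, since $A$ has exponent $d$.
\end{proof}

\subsection{Cells and test elements}
Fix $U$ as in Lemma~\ref{frames}. Its rank $\rho$ will be specified in \S\ref{random}.

\begin{lemma}\label{cells}
There are a subset $C\subset A$ containing $1$, a finitely generated group $K\leq H$ and elements $t_\sigma\in K\cap D'$ $(\sigma\in S)$ with the following properties.
\begin{enumerate}[(i)]
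\item The sets $Cu$ $(u\in U)$ are pairwise disjoint.
\item If $\bar b\notin C$, then $\omega_b(t_\sigma)=1$ for all $\sigma$.
\item If $\bar b\in C$, then $\omega_b(K)=F$ and $\sigma\mapsto\omega_b(t_\sigma)$ is an automorphism of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in U\setminus\{1\}$, choose $h_u\in N_u\setminus N_1$. Let $K\leq H$ be finitely generated, with $\omega(K)=F$, and containing all $h_u$ and $\tilde uh_u\tilde u\inv$. Set $C=\{\beta\mid K\cap N_\beta=K\cap N_1\}$. Since $\tilde uh_u\tilde u\inv\in K\cap N_1$, each $\beta\in C$ satisfies $h_u\in N_{\beta u}$, whence $\beta u\notin C$. This proves (i).

There are only finitely many groups $K\cap N_\beta$, and they have index at most $|F|$ in $K$. If $\beta\notin C$, then $\omega(K\cap N_\beta)$ is thus a non-trivial normal subgroup of $F$, and contains $S$. As $S$ is perfect, taking iterated commutators shows that the derived group of $K\cap\bigcap_{\beta\notin C}N_\beta$ also has an image containing $S$. Choose $t_\sigma$ in this derived group with $\omega(t_\sigma)=\sigma$. Then (ii) holds. So does (iii), because for $\bar b\in C$ the restrictions of $\omega_b$ and $\omega$ to $K$ differ by an automorphism of $F$.
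\end{proof}

Put $\kappa(\beta)=u$ if $\beta\in Cu$, and leave $\kappa$ undefined outside $CU$. Thus $\kappa(u\beta)=u\kappa(\beta)$ for $u\in U$. For a map $s\colon U\to S$, define the \textbf{test element} $g_s=\prod_{u\in U}\tilde u\inv t_{s(u)}\tilde u$, in any fixed order. For each $b\in D^\times$ there is $\iota_b\in\Aut(S)$, independent of $s$, with
\begin{equation}\label{test}
\omega_b(g_s)=\begin{cases}\iota_b\bigl(s(\kappa(\bar b))\bigr)&\text{if $\kappa(\bar b)$ is defined,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}

We need two constants, depending only on $F$ and $d$. For each coset of $S$ in $F$, choose two visible primes, and powers $\pi,\pi'\geq|S|^d$ of them. Let $R$ be an upper bound for the products $\pi\pi'$. By Ramsey's theorem there is $T_0\geq 1$ with the following property: if the subsets of a set with more than $T_0$ elements are given two colors, then there is a subset with $R$ elements on whose subsets the color depends only on the cardinality.

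Call a family $s_1,\dots,s_T\colon U\to S$ \textbf{rich} if, for every $Y\subset U$ with $|Y|\leq d2^R$ and all maps $s_1',\dots,s_T'\colon Y\to S$, there is $\gamma\in U$ with $s_i(\gamma y)=s_i'(y)$ for all $i$ and all $y\in Y$. For fixed $T$, rich families exist when $\rho$ is large. Indeed, $Y$ has at least $|U|/(d2^R)^2$ disjoint translates. A random family therefore fails a given requirement with probability exponentially small in $|U|$, while the number of requirements is polynomial in $|U|$. We fix a rich family and write $g_i=g_{s_i}$.

\subsection{Centralizers}

\begin{prop}\label{centralizer}
Let $w\in D^\times$ be such that the elements $q_j=\kappa(\bar w^j)$ $(0\leq j<d)$ are defined and pairwise distinct. Then all but at most $T_0$ indices $i$ have the following property: if $z\in D^\times$ commutes with $g_iw$ modulo $M$, then $\kappa(\bar z)$ is defined and is one of the $q_j$.
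\end{prop}
\begin{proof}
For $\beta\in A$, set $\chi(\beta)=1$ if $\kappa$ takes all the values $q_0,\dots,q_{d-1}$ on $\beta\langle\bar w\rangle$, and $\chi(\beta)=0$ otherwise. In the first case the $d$ points $\beta\bar w^j$ take each of these values exactly once.

Suppose that more than $T_0$ indices $i$ fail, with witnesses $z_i$. Then $\chi(\bar z_i)=0$. Write $\beta_I=\prod_{i\in I}\bar z_i$. There is a set $\Sigma$ of $R$ failing indices such that, for $I\subset\Sigma$, the value $\chi(\beta_I)=\chi_{|I|}$ depends only on $|I|$. We have $\chi_0=1$ and $\chi_1=0$.

Choose $\Sigma_1\subset\Sigma$ with $|S|^d$ elements, and identify its elements $i$ with the tuples $(\sigma_0,\dots,\sigma_{d-1})\in S^d$. Let $Y$ be the set of values of $\kappa$ at the points $\beta_I\bar w^j$, where $I\subset\Sigma$. By richness there is $\gamma\in U$ such that, for each $i=(\sigma_0,\dots,\sigma_{d-1})\in\Sigma_1$,
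\begin{equation}\label{pattern}
s_i(\gamma q_j)=\sigma_j\ \text{ for all }j,\qquad s_i(\gamma y)=1\ \text{ for all other }y\in Y.
\end{equation}
Let $b_I$ be a representative of $\gamma\beta_I$. For any $b\in D^\times$ we have
\begin{equation}\label{holonomy}
\omega_b\bigl((g_iw)^d\bigr)=\omega_b(g_i)\,\omega_{bw}(g_i)\cdots\omega_{bw^{d-1}}(g_i)\,\omega_b(w^d).
\end{equation}
The left side is unchanged when $b$ is replaced by $bz_i$, and the first $d$ factors on the right lie in $S$. Hence all the cosets $S\omega_{b_I}(w^d)$ are conjugate to a single coset $S\eta\subset F$. Let $p$ be one of the two primes chosen for $S\eta$, with associated functions $\varphi$, $a$ and $\psi$. Set
$$h_i(I)=\varphi\bigl(\omega_{b_I}((g_iw)^d)\bigr)\qquad(i\in\Sigma_1,\ I\subset\Sigma).$$
This does not depend on the representative $b_I$. Since $A$ is Abelian, it follows that $h_i(I\cup\{i\})=h_i(I)$.

Give $i=(\sigma_0,\dots,\sigma_{d-1})$ the weight $a_i=a(\sigma_0)a_0(\sigma_1)\cdots a_0(\sigma_{d-1})$, where $a_0$ is again the indicator function of $1\in S$ minus $1/|S|$.

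\claim{1}{For all $I\subset\Sigma$, we have $\sum_{i\in\Sigma_1}a_ih_i(I)\in\chi_{|I|}+p\ZZ_{(p)}$.}
We use (\ref{test}), (\ref{pattern}) and (\ref{holonomy}). If $\chi(\beta_I)=0$, then some $q_j$ is missed, so $h_i(I)$ does not depend on $\sigma_j$. The sum is then $0$.

If $\chi(\beta_I)=1$, each $\sigma_j$ occurs exactly once in (\ref{holonomy}), twisted by an automorphism independent of $i$. Conjugating in $\Aut(S)$, we may write $h_i(I)=\varphi(\sigma_0x)$ with $x=x(\sigma_1,\dots,\sigma_{d-1})$. Here $x$ lies in a fixed conjugate of $S\eta$, and runs once through this coset when any one variable runs through $S$. Summing over $\sigma_0$ with the weights $a(\sigma_0)$ gives $\psi(x)$. The mean of $\psi(x)$ over any of the other variables is zero. The total is therefore $\psi(x(1,\dots,1))\in1+p\ZZ_{(p)}$.

\claim{2}{If $\pi$ is the chosen power of $p$, then $\chi_{t+\pi}=\chi_t$ for $0\leq t\leq R-\pi$.}
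Let $I_0\subset\Sigma\setminus\Sigma_1$. For each $i\in\Sigma_1$ we have $\sum_{I\subset\Sigma_1}(-1)^{|I|}h_i(I_0\cup I)=0$. By Claim~1, the finite differences of order $|S|^d$ of the sequence $\chi_0,\dots,\chi_R$ vanish modulo $p$. Hence so do those of order $\pi$. As $(1-X)^\pi\equiv1-X^\pi$ modulo $p$, and the sequence takes its values in $\{0,1\}$, the claim follows.

\medskip
The same holds for the second prime and its power $\pi'$. Choose $0<t<\pi'$ with $t\pi\equiv1$ modulo $\pi'$. Then $\chi_0=\chi_{t\pi}=\chi_1$, a contradiction.
\end{proof}

\subsection{Colors of random sums}\label{random}
Set $J_0=(r+1)^{d-1}$ and $\theta=1/(4drJ_0)$. Let $\delta>0$ be small. The constants implied by the notation $O(\delta)$ will depend only on $r$ and $d$, and we take $\delta$ so small that the finitely many such terms below are less than $\theta^2$. We then choose $T\geq T_0/\delta$. Finally we choose $\rho$ so large that $2^{-\rho}\leq\delta$ and that a rich family of size $T$ exists. If $0\neq j\in\ZZ/d$ and $u\in U$ is random, then $u^j$ takes any given value with probability at most $\delta$.

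Call $y\in D$ \textbf{colored} if $y\neq0$ and $\kappa_j(y):=\kappa(\bar y^j)$ is defined for all $j\in\ZZ/d$. The maps $\kappa_j$ are invariant under multiplication by $k^\times$.

Let $\Xi=U\times\{1,\dots,T\}$. For $\xi=(u,i)\in\Xi$, put $u_\xi=u$ and choose $c_\xi\in\tilde ug_i\inv M$. As $M$ is Zariski dense, we can arrange that the vectors attached to any $r$ distinct indices form a basis of $D$ over $k$. Each $c_\xi$ is colored, with $\kappa_j(c_\xi)=u_\xi^j$.

\begin{lemma}\label{steps}
Let $\xi,\xi_1,\dots,\xi_Q\in\Xi$ be random, where $Q\leq2rJ_0$. Write $u_q=u_{\xi_q}$, and fix $\lambda_1,\dots,\lambda_Q\in k^\times$. Each of the following holds with probability $1-O(\delta)$.
\begin{enumerate}[(i)]
\item Given a colored $y$: for all $\lambda\in k$ the point $y+\lambda c_\xi$ is colored, and for each $j$ there is $j'$ with $\kappa_j(y+\lambda c_\xi)=\kappa_{j'}(y)\,u_\xi^{\,j-j'}$.
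\item Given a colored $y$, an index $e\in\ZZ/d$ and $u_0\in U\setminus\{\kappa_e(y)\}$: the point $y'=y+\sum_q\lambda_qc_{\xi_q}$ is colored and $\kappa_e(y')\neq u_0$.
\item The $u_q$ are independent over $\ZZ/d$, the sums $y_I=\sum_{q\in I}\lambda_qc_{\xi_q}$ $(I\neq\varnothing)$ are colored, and there are $e_1,\dots,e_Q\in\ZZ/d$ with sum $1$ such that, for all $I\neq\varnothing$,
$$\kappa_{e_I}(y_I)=\prod_{q\in I}u_q^{e_q},\qquad\text{where }e_I=\sum_{q\in I}e_q.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\xi=(u,i)$ and $w=\tilde u\inv y$. The elements $\kappa(\bar w^j)=\kappa_j(y)u^{-j}$ are distinct with probability $1-O(\delta)$. Assume that they are, and that $i$ is not one of the exceptions of Proposition~\ref{centralizer}. Then $\bar w\neq1$, so $z=c_\xi\inv y+\lambda$ is non-zero. All powers of $z$ commute with $c_\xi\inv y\in Mg_iw$. Hence each $\kappa(\bar z^j)$ is defined and equals some $\kappa(\bar w^{j'})$. Since $y+\lambda c_\xi=c_\xi z$, this is the assertion.

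(ii) Add one term at a time and apply (i). At each step, $\kappa_e$ either keeps its value or becomes $\kappa_{j'}u_q^{e-j'}$ with $j'\neq e$, where $\kappa_{j'}$ is evaluated at the previous point. The probability that one of these elements equals $u_0$ is $O(\delta)$.

(iii) With probability $1-O(\delta)$, the $u_q$ are independent, and the conclusion of (i) holds for $y_I$ and $\xi_q$ whenever $q\notin I$ and $y_I$ is colored. Assume this. By induction on $|I|$, each $y_I$ is colored and $\kappa_j(y_I)=\prod_{q\in I}u_q^{f_q}$ with $\sum f_q=j$. The exponents are unique, by independence. If $|I|\geq2$ and $q\in I$, then (i) and uniqueness give
$$\kappa_{j-f_q}(y_{I\setminus\{q\}})=\prod_{q'\in I\setminus\{q\}}u_{q'}^{f_{q'}}.$$
Let the $e_q$ be the exponents of $\kappa_1$ at the full sum, and remove the indices outside $I$ one at a time.
\end{proof}

Let $0\neq e\in\ZZ/d$. A subset $Z\subset D$ is \textbf{$e$-negligible} if, for a proportion at least $\theta$ of the indices $\xi\in\Xi$, every colored point $y\in c_\xi+Z$ satisfies $\kappa_e(y)=u_\xi^e$. Let $X_0=\{c_\xi\mid\xi\in\Xi\}$.

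\begin{lemma}\label{asym}
If $\varepsilon\in k^\times$, then $\varepsilon X_0$ and $\varepsilon\inv X_0$ are not both $e$-negligible.
\end{lemma}
\begin{proof}
Otherwise, for a proportion at least $\theta^2$ of the pairs $(\xi,\xi')$, the point $c_\xi+\varepsilon c_{\xi'}$ can be colored only if $u_\xi^e=u_{\xi'}^e$. But with probability $1-O(\delta)$ it is colored and $u_\xi^e\neq u_{\xi'}^e$.
\end{proof}

The next proposition is the place where the finite dimension of $D$ controls sums.

\begin{prop}\label{dominate}
For every finite $X\subset D$ there is a finite set $P\subset k^\times$ with the following property. For all $J\leq J_0$ and $\nu_1,\dots,\nu_J\in k^\times$, there exist $j\leq J$, $e\neq0$ and $\lambda\in P$ such that
$$\sum_{i\leq j}\frac{\nu_i}{\lambda\nu_j}X+\sum_{i>j}\frac{\nu_i}{\nu_j}X\quad\text{is $e$-negligible.}$$
\end{prop}
\begin{proof}
For a finite $P\subset k^\times$, a \emph{random $P$-sum} is $\sum_{l=1}^r\lambda_lc_{\xi_l}$ with random $\lambda_l\in P$ and $\xi_l\in\Xi$. Say that $P$ \emph{absorbs} a finite set $Z\subset D$ if, conditionally on any distinct $\xi_1,\dots,\xi_r$, translation by an element of $Z$ moves the law of this sum by at most $\delta$. The $c_{\xi_l}$ then form a basis, so a suitable F\o lner set of $(k,+)$ absorbs $Z$. Note that the $\xi_l$ are distinct with probability $1-O(\delta)$.

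Define successively, for $i=1,\dots,J_0$:
\begin{itemize}
\item the finite set $X_i=X\cup\bigcup_{i'<i}P_{i'}X$;
\item a set $P_i'$ which absorbs $X_i$;
\item a set $P_i$ which absorbs the set of all values of a random $P_i'$-sum.
\end{itemize}
Let $P=\bigcup P_i$. Given the $\nu_i$, let $x=\sum\nu_ix_i$ and $x'=\sum\nu_ix_i'$, where $x_i$ is a random $P_i$-sum and $x_i'$ is a random $P_i'$-sum. Then $x+x'$ is a sum of $2rJ$ terms, to which we apply Lemma~\ref{steps}(iii).

\claim{1}{With probability $1-O(\delta)$, the exponents $e_q$ of all terms of $x'$ vanish.}
Let $U_x$ be the group generated by the $u_q$ attached to the terms of $x$. By Lemma~\ref{steps}(iii) applied to $x$, we have $\kappa_1(x)\in U_x$ with probability $1-O(\delta)$. Condition on $x'$ and on the indices $\xi_q$ of $x$, assumed distinct within each $x_i$. The laws of $x$ and $x+x'$ are then at distance $O(\delta)$. Hence $\kappa_1(x+x')\in U_x$ with probability $1-O(\delta)$. The claim follows from the independence of the $u_q$.

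\claim{2}{There are $j$, $e\neq 0$ and $\lambda\in P_j$ such that, for a proportion at least $\theta$ of the $\xi\in\Xi$, we have $\kappa_e(\lambda\nu_jc_\xi+x')=u_\xi^e$ with probability at least $\theta$.}
The exponents have sum $1$. So in the event of Claim~1, some term $\nu_j\lambda_qc_{\xi_q}$ of $x$ has an exponent $e\neq0$. Apply Lemma~\ref{steps}(iii) with $I$ consisting of this term and the terms of $x'$. This gives $\kappa_e(\nu_j\lambda_qc_{\xi_q}+x')=u_q^e$. There are fewer than $drJ_0$ pairs $(q,e)$, so for one of them this equality has probability at least $2\theta$. Fix a value $\lambda$ of $\lambda_q$ for which the conditional probability is still at least $2\theta$. The claim follows by averaging over $\xi_q$.

\medskip
Let $\xi$ be as in Claim~2, and let $y\in\lambda\nu_jc_\xi+\sum_i\nu_iX_i$ be colored. Since $P_i'$ absorbs $X_i$, the laws of $y+x'$ and $\lambda\nu_jc_\xi+x'$ are at distance $O(\delta)$. Thus $\kappa_e(y+x')=u_\xi^e$ with probability at least $\theta-O(\delta)$. By Lemma~\ref{steps}(ii), this forces $\kappa_e(y)=u_\xi^e$. Now divide by $\lambda\nu_j$, and note that $X_i$ contains $X$ for all $i$, and $\lambda X$ for $i>j$.
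\end{proof}

\subsection{Construction of an absolute value}
We recall a theorem of D\"urbaum and Kowalsky (see~\cite[Theorem~B.1]{EP}). Consider a non-discrete Hausdorff ring topology on a field, and assume that for each neighborhood $V$ of $0$ there is another one, $V'$, such that $xy\in V'$ implies $x\in V$ or $y\in V$. Then the topology is defined by a non-trivial absolute value or a non-trivial valuation. On the finitely generated field $k$, a valuation has finite rank, and defines the same topology as its coarsening of rank one. So on $k$ such a topology always comes from an absolute value.

Let $H_C=\{x\in D^\times\mid C\bar x=C\}$.

\begin{prop}\label{absolute}
There is a non-trivial absolute value on $k$ for which $H_C$ is not dense in $D^\times$.
\end{prop}
\begin{proof}
Let ${}^*k$ and ${}^*D=D\otimes_k{}^*k$ be the ultrapowers with respect to a non-principal ultrafilter on $\mathbb N$. The maps $\kappa_j$ extend to ${}^*D$, so that negligibility makes sense for subsets of ${}^*D$. By \L o\'s's theorem, Lemma~\ref{asym} and Proposition~\ref{dominate} hold for $\varepsilon,\nu_i\in{}^*k^\times$, with the same finite sets $X\subset D$ and $P\subset k^\times$. As $\Xi$ is finite, a directed union of $e$-negligible sets is $e$-negligible.

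For $e\neq0$ and finite $X\subset D$, set
$$V_e(X)=\{\varepsilon\in k\mid\varepsilon X\text{ is $e$-negligible}\},\qquad\mm_e=\{\varepsilon\in{}^*k\mid\varepsilon D\text{ is $e$-negligible}\}.$$
Then $\mm_e=\bigcap_X{}^*V_e(X)$. This is a countable intersection, so the $\aleph_1$-saturation of the ultrapower applies to it. Clearly $k\mm_e\subset\mm_e$. By Lemma~\ref{asym}, $\mm_e$ never contains an element together with its inverse.

Let $(\nu_1,\dots,\nu_J)$ be a tuple in ${}^*k^\times$. Call $j$ an \emph{$e$-leader} of this tuple if
$$\sum_{i>j}(\nu_i/\nu_j)D\ \text{ is $e$-negligible,}\qquad\text{and}\qquad\nu_j/\nu_i\notin\mm_e\ \text{ for all }i<j.$$

\claim{1}{Every tuple of length at most $J_0$ has an $e$-leader for some $e$ with $\mm_e\neq0$.}
Apply Proposition~\ref{dominate} to an increasing sequence of finite sets $X\supset X_0\cup\{0\}$ exhausting $D$. We may assume that $j$ and $e$ are the same for all of them. The first condition follows. For $i<j$, the set $(\nu_i/\lambda\nu_j)X_0$ is $e$-negligible for some $\lambda\in k^\times$, so the second condition follows from Lemma~\ref{asym}. The term $i=j$ shows that $V_e(X)\neq\{0\}$ for all $X$, whence $\mm_e\neq0$ by saturation.

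\claim{2}{There is $e$ with $\mm_e\neq0$ such that every tuple of length at most $r+1$ has an $e$-leader.}
Otherwise, choose for each $e$ with $\mm_e\neq0$ a tuple $(\nu^e_i)_i$ of length at most $r+1$ without $e$-leader. The products $\prod_e\nu^e_{i_e}$, ordered lexicographically by their indices, form a tuple of length at most $J_0$. By Claim~1 it has an $e$-leader for one of these $e$. Fix all indices of this leader except $i_e$. The resulting subtuple is a multiple of $(\nu_i^e)_i$, in the same order, and it has an $e$-leader. This is a contradiction.

\medskip
Fix such an $e$ and write $\mm=\mm_e$.

\claim{3}{If $\varepsilon_1,\dots,\varepsilon_r\in\mm$, then $\sum_l\varepsilon_lD$ is $e$-negligible. In particular, $\mm$ is an additive group.}
Discard the zero terms. The leader of $(1,\varepsilon_1,\varepsilon_2,\dots)$ can only be its first entry.

\claim{4}{If $\varepsilon\in\mm$ and $\mu\in{}^*k^\times$ satisfies $\mu\inv\notin\mm$, then $\mu\varepsilon\in\mm$.}
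Assume $\varepsilon\neq0$ and consider $(1,\mu\varepsilon,\varepsilon)$. The third entry is not a leader since $\varepsilon\in\mm$, and the second is not since $\mu\inv\notin\mm$. So the first entry is a leader.

\medskip
Thus $\mm$ is a non-zero $k$-subspace of ${}^*k$ with $\mm\cap k=0$. By Claim~4 we have $\mm\mm\subset\mm$, and $xy\in\mm$ implies $x\in\mm$ or $y\in\mm$. By saturation, these properties say precisely that the sets $V_e(X)$ are a basis of neighborhoods of $0$ for a topology satisfying the hypotheses of the D\"urbaum--Kowalsky theorem. We obtain a non-trivial absolute value on $k$ whose set of infinitesimals in ${}^*k$ is $\mm$.

Suppose that $H_C$ is dense in $D^\times$, and choose $u_0\in U$ with $u_0^e\neq1$. The coset $\tilde u_0H_C$ is dense as well, so its ultrapower contains an element $z$ infinitely close to $1$. Writing $z-1$ in a basis of $D$, we get $z\in1+\sum_{l=1}^r\varepsilon_lD$ with $\varepsilon_l\in\mm$. For every $\xi\in\Xi$, the point $c_\xi z\in c_\xi+\sum_l\varepsilon_lD$ is colored, and $\kappa_e(c_\xi z)=(u_\xi u_0)^e\neq u_\xi^e$. This contradicts Claim~3.
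\end{proof}

\subsection{The residue algebra}
We can now reach the desired contradiction.

\begin{proof}[Proof of Theorem~\ref{1}]
Let $|\cdot|$ be the absolute value of Proposition~\ref{absolute}. Let $\hat k$ be the completion of $k$, and set $\hat D=D\otimes_k\hat k$. Fix $\sigma\in S\setminus\{1\}$ and write $t=t_\sigma\in D'$.

\claim{1}{The element $t$ is not in the closure of $M$.}
Every $g\in tM$ satisfies $\{\beta\mid g\notin N_\beta\}=C$, so its centralizer in $D^\times$ lies in $H_C$. Suppose that $t$ is in the closure of $M$. Then $M$ lies in the closure of $tM$.

The elements $x\in D^\times$ such that $x^E$ has $n$ distinct eigenvalues form a non-empty Zariski open set, and hence a dense set. For such an $x$, the field $k[x^E]$ is a maximal subfield, so $x=f(x^E)$ for some polynomial $f$ over $k$. As $x^E\in M$, we can choose $g\in tM$ close to $x^E$. Then $f(g)$ is close to $x$ and belongs to $H_C$. Thus $H_C$ is dense, a contradiction.

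\claim{2}{The absolute value is non-archimedean and extends to $D$.}
The closure of $M$ in $\hat D^\times$ is a non-central normal subgroup containing all $E$-th powers. If $\hat D$ is not a division algebra, this closure contains $[\hat D^\times,\hat D^\times]$, by Dieudonn\'e's theorem~\cite[Ch.~IV]{Artin}. If $\hat D$ is Hamilton's quaternion algebra, it is all of $\hat D^\times$. Both cases contradict Claim~1. So $\hat D$ is a division algebra over a complete non-archimedean field, and the absolute value extends to it (see~\cite{Wadsworth}).

\medskip
By Claim~1 there is $0<\varepsilon<1$ such that $t\notin MW$, where $W$ is the normal subgroup $\{h\in H\mid|h-1|<\varepsilon\}$.

\claim{3}{Some surjective homomorphism $\omega'\colon H\to F$ is trivial on $W$.}
Suppose first that each finite subset of $W$ is killed by some $\omega_b$ with $\bar b\in C$. By compactness of $F^H$, a limit of such maps kills $W$. This limit is surjective, since they all map the finitely generated group $K$ onto $F$.

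Otherwise, there is a finite $W_0\subset W$ which is killed by no $\omega_b$ with $\bar b\in C$. The image $\Lambda$ of $\langle K,W_0\rangle$ in $H/M$ is finite. Let $\Lambda_0$ be the normal closure in $\Lambda$ of the elements $t_\tau$ $(\tau\in S)$. By Lemma~\ref{cells}, it is a subdirect product of copies of $S$, and hence a product of minimal normal subgroups of $\Lambda$. Since $t\notin MW$, one of these, say $\Lambda_1$, meets the image of $W$ trivially, and so commutes with $W_0$. Choose $b$ with $\omega_b(\Lambda_1)\neq1$. Then $\bar b\in C$, so $\omega_b(\Lambda)=F$ and $\omega_b(\Lambda_1)\supset S$. It follows that $\omega_b(W_0)\subset\centra_F(S)=1$, a contradiction.

\medskip
Let $O^\times=\{x\in D\mid|x|=1\}$ and $O^1=\{x\in D\mid|x-1|<1\}$. For $g,h\in O^1$ we have $|[g,h]-1|\leq|g-1|\,|h-1|$. Hence a finitely generated subgroup of $H\cap O^1$ is nilpotent modulo $W$. The normal subgroup $\omega'(H\cap O^1)$ of $F$ is therefore nilpotent, and so trivial.

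Since $[H,H]\leq D'\leq O^\times$, the subgroup $[O^\times,O^\times]$ of $H$ has a non-solvable image under $\omega'$. By the preceding paragraph, $\omega'$ factors on this subgroup through its image in $O^\times/O^1$. That image is the commutator subgroup of the multiplicative group of the residue division algebra. The residue algebra is finite-dimensional over the residue field of $k$. This field has smaller dimension than $k$, by the dimension inequality~\cite[Theorem~3.4.3]{EP}. We have found a counterexample whose center has smaller dimension than $k$, against the choice of $D$.
\end{proof}

\section{Proof of Theorem 2}

Let $Z$ be the centralizer of a maximal $k$-split torus of $G$, and let $G(k)^+$ be the subgroup generated by the rational points of the unipotent radicals of the parabolic $k$-subgroups. We use two results of Borel and Tits~\cite[6.7 and 6.11]{BT}: the group $G(k)^+$ has no proper subgroup of finite index when $k$ is infinite, and $G(k)=G(k)^+Z(k)$.

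\begin{proof}[Proof of Theorem~\ref{2}]
Let $\phi\colon G(k)\to F$ be a surjection onto a finite group. By the results just quoted, $F=\phi(Z(k))$. Let $\tilde Z$ be the simply connected cover of the derived group of $Z$. It is anisotropic of inner type $A$, so $\tilde Z(k)=\prod_i\SL_1(D_i)$ for finite-dimensional division algebras $D_i$. The commutator map of $Z$ lifts to a $k$-morphism $Z\times Z\to\tilde Z$ (see~\cite[2.0.2]{Deligne}). Hence $[F,F]$ is contained in the image of $\tilde Z(k)$. This image is generated by commuting subgroups, each of which is solvable by Theorem~\ref{1}. Thus $F$ is solvable.
\end{proof}

\section{Proof of Theorem 3}

\begin{proof}[Proof of Theorem~\ref{3}]
Let $\Delta$ be an irreducible factor of the associated building. It is finite and thick, and $G(k)$ acts strongly transitively on it. By Theorem~\ref{2}, the group induced on $\Delta$ is solvable. A minimal normal subgroup $V$ of this group is thus an elementary Abelian $p$-group. By Tits' transitivity lemma~\cite[Lemma~6.61]{AB}, it is transitive on the chambers. Being Abelian, it is simply transitive, so the number of chambers is a power of $p$.

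Fix a chamber $c$. For each Coxeter generator $s$, let $V_s$ be the stabilizer in $V$ of the $s$-panel of $c$; it is transitive on this panel. If $s\neq t$, then $V_sV_tc$ is the set of chambers at Weyl distance $1$, $s$, $t$ or $st$ from $c$. Since $V_sV_t=V_tV_s$, we get $st=ts$. As $\Delta$ is irreducible, it has rank one.
\end{proof}

\end{document}
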